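\documentclass[12pt]{article}
\usepackage[top=3cm,bottom=3cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\def\R{\mathbf R}
\def\Z{\mathbf Z}
\def\P{\mathbf P}
\def\e{\varepsilon}
\def\HS{\mathrm{HS}}
\DeclareMathOperator\sinc{sinc}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\dist{dist}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\begin{document}
\title{Crystallization of Fekete points on the square\\ at the checkerboard lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Fekete points of total degree $n$ on the square crystallize. In rescaled arccosine coordinates, all but $O(n)$ of these $N=(n+1)(n+2)/2$ points have a neighborhood close to the checkerboard lattice, with the diagonals of one direction possibly slid along themselves. The result is also local: a region of diameter $R$ contains only $O(R\log^3R)$ exceptional points, uniformly in its position and in $n$. We determine the logarithm of the maximal Vandermonde determinant up to $O(n)$ and show that the Padua points attain it to this accuracy. On cubes of dimension three and higher, the corresponding determinant formula fails by a factor exponential in the number of points.
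\end{abstract}

\section{Introduction}

Given positive integers $d$ and $n$, let $\P_n$ be the space of polynomials of total degree at most $n$ in $d$ variables, and let $N=\dim\P_n$. Put $\varphi_0=1$ and $\varphi_k=\sqrt2\,T_k$ for $k\ge1$, where $T_k$ is the Chebyshev polynomial. The products $\varphi_k(x)=\prod_i\varphi_{k_i}(x_i)$ with $|k|\le n$ form a basis of $\P_n$, orthonormal for the product Chebyshev probability measure. For a set $X$ of $N$ nodes in $[-1,1]^d$ we define
\begin{equation}
  V(X)=\big|\det(\varphi_k(x))_{|k|\le n,\ x\in X}\big|,\qquad V_n=\max_XV(X).
\end{equation}
A maximizer is called a set of \emph{Fekete points}; this notion does not depend on the basis. Our goal is to describe these points when $d=2$.

Two kinds of nodes are standard for total degree interpolation on the square. The first are the explicit checkerboard nodes, which include the Padua, Xu and Morrow--Patterson points \cite{Bos06,Bos07,Xu17}. Cao, Ghimire and Wang \cite{CGW} found the Lagrange basis polynomials of a general checkerboard set. The second are the Fekete points, about which much less is known. On the interval they are the Legendre--Lobatto points \cite{Fejer}, and for tensor product spaces they are the corresponding grids \cite{BTW}. For total degree, the leading asymptotics of $V_n$ and the limiting distribution of the points come from pluripotential theory \cite{BBW,BBCL}. Landau's method \cite{Landau} has been used to estimate local densities of Fekete points on spheres and complex manifolds \cite{MO,LO}. These results do not say how neighboring points are arranged. Likewise, the elementary bounds $N!\le V_n^2\le(2^dN)^N$ leave an undetermined factor $e^{O(N)}$.

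We will show that the two kinds of nodes have the same local structure, up to a sliding of diagonals. Throughout, we use the coordinates
\begin{equation}\label{z}
  x_i=\cos(\pi z_i/n),\qquad z\in D=[0,n]^d,
\end{equation}
and regard $X$ as a subset of $D$. For $d=2$, the Padua points then look locally like the checkerboard lattice $\{(r,u)\in\Z^2:r+u\text{ even}\}$. A \emph{sheared checkerboard} is a translate of a set
\begin{equation}\label{sheared}
  \{(i+\alpha_j)(1,\pm1)+j(1,\mp1):~i,j\in\Z\},
\end{equation}
with a fixed choice of signs and arbitrary real $\alpha_j$. A node $x\in X$ is \emph{$(\rho,\e)$-regular} if there is a sheared checkerboard $\Lambda$ such that, within distance $\rho$ of $x$, every node is $\e$-close to a point of $\Lambda$ and every point of $\Lambda$ is $\e$-close to a node.

We prove that $V_n^2=N^Ne^{O(n)}$ on the square, and that for any fixed $\rho$ and $\e$ all but $O(n)$ Fekete points are $(\rho,\e)$-regular. More locally, every diamond of radius $R$ in $D$ contains $R^2+O(R\log^2R)$ Fekete points, of which only $O(R\log^3R)$ are irregular. To our knowledge, this is the first description of the microscopic arrangement of total degree Fekete points on a planar domain. We do not decide whether the sliding in \eqref{sheared} actually occurs, and we obtain no new bound for the Lebesgue constant.

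The closest earlier work is that of Huang \cite{Huang}. He showed that polynomial spaces on symmetric convex bodies are locally Paley--Wiener spaces, and that asymptotically isometric sampling with $N+o(N)$ nodes requires an orthogonal basis of exponentials in the local model. Our passage to a local limit, and the use of nonspectrality for $d\ge3$, follow the same line of thought. The new point is that maximizing the determinant forces near isometry on the square, in every subregion, with an error of the order of the perimeter up to logarithms.

Section 2 collects some lemmas. Section 3 treats the maximal determinant in all dimensions, and Section 4 contains the local estimates and the crystallization theorem.

\section{Preliminary results}

The letter $C$ denotes constants that may depend on $d$ and, where they occur, on a test function $g$ and on $\rho,\e$. All functions are real unless they are exponentials. We write $\sinc\tau=\sin(\pi\tau)/(\pi\tau)$, and $\sinc s=\sinc s_1\sinc s_2$ for $s\in\R^2$.

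Let $W$ be the group generated by the reflections in the facets of $D$, and put
$$\Omega=\{\xi\in\R^d:~|\xi_1|+\cdots+|\xi_d|\le1/2\}.$$
Through \eqref{z}, the elements of $\P_n$ are the $W$-invariant trigonometric polynomials on $\R^d$ whose exponentials $e^{2\pi i\xi\cdot z}$ have $\xi\in\Omega$. Their norm is given by $\|p\|^2=n^{-d}\int_Dp^2$. Let $PW$ be the space of functions in $L^2(\R^d)$ with Fourier transform supported in $\Omega$. By Poisson summation,
\begin{equation}\label{periodize}
  \sum_{w\in W}f\circ w\in\P_n\qquad\text{for every integrable } f\in PW.
\end{equation}
A set is called \emph{separated} if any two of its points differ by at least $1/\pi$ in some coordinate $z_i$.

\begin{lem}\label{lem-basic}
Let $X$ be a Fekete set with Lagrange basis polynomials $\ell_x$, $x\in X$.
\begin{enumerate}[(i)]
\item Every minor of a matrix $(\ell_x(y))_{x\in X,\,y\in Y}$, with $Y\subset\R^d$ finite, has absolute value at most $1$. In particular $|\ell_x|\le1$.
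\item $X$ is separated. Hence a unit cube contains at most $C$ of the points $wx$ with $w\in W$ and $x\in X$, counted with multiplicity.
\item For $p\in\P_n$, $f\in PW$ and any separated set $\Lambda$,
$$\sum_{x\in X}p(x)^2\le C\int_Dp^2,\qquad \sum_{\lambda\in\Lambda}f(\lambda)^2\le C\|f\|_2^2.$$
\end{enumerate}
\end{lem}
\begin{proof}
A minor in (i) equals $\pm V(X')/V(X)$, where $X'$ is obtained from $X$ by exchanging the nodes in question. If $x+v$ is another node, then $\tau\mapsto\ell_x(x+\tau v)$ is bounded by $1$, has exponential type at most $\pi\max_i|v_i|$, and changes from $1$ to $0$ on $[0,1]$. Bernstein's inequality gives (ii). For (iii), take a Schwartz function $\eta$ with $\hat\eta=1$ on $\Omega$. Then $f=f*\eta$, so $f^2\le Cf^2*|\eta|$, and the same holds for $p$. It remains to sum over the nodes.
\end{proof}

For $0<\lambda\le C$ we have $(\lambda-1)^2\le C'(\lambda-1-\log\lambda)$. Therefore a positive definite matrix $G$ of size $m$ and of bounded norm satisfies
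\begin{equation}\label{HS}
  \|G-I\|_\HS^2\le C\,(\tr G-m-\log\det G),
\end{equation}
where $\|\cdot\|_\HS$ is the Hilbert--Schmidt norm.

Fix Schwartz functions $g_1,g_2,\ldots$ that are dense in $PW$. For a separated set $\Lambda$ and a Schwartz function $g\in PW$, define
\begin{equation}
  \Delta_g(t;\Lambda)=\sum_{\lambda\in\Lambda}g(\lambda-t)^2-|\Omega|\,\|g\|_2^2.
\end{equation}
Recall that $\Lambda$ is a \emph{spectrum} of $\Omega$ if the functions $e^{2\pi i\lambda\cdot\xi}$, $\lambda\in\Lambda$, form an orthogonal basis of $L^2(\Omega)$. The planar classification in the next lemma is due to Jorgensen and Pedersen \cite{JP}; we include the short argument.

\begin{lem}\label{lem-limit}
Suppose that $\Lambda_1,\Lambda_2,\ldots$ are separated and that
$$\lim_{j\to\infty}\int_{|t|\le1}\Delta_{g_i}(t;\Lambda_j)^2\,dt=0\qquad\text{for every } i.$$
Then a subsequence converges locally to a spectrum of $\Omega$. If $d=2$, every spectrum of $\Omega$ is a sheared checkerboard.
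\end{lem}
\begin{proof}
A subsequence converges locally to a separated set $\Lambda$. By the decay of $g_i$, the functions $\Delta_{g_i}(t;\Lambda_j)$ converge uniformly on $|t|\le1$, so $\Delta_{g_i}(0;\Lambda)=0$. Density and Lemma \ref{lem-basic}(iii) give
\begin{equation}\label{parseval}
  \sum_{\lambda\in\Lambda}f(\lambda)^2=|\Omega|\,\|f\|_2^2,\qquad f\in PW.
\end{equation}
The reproducing kernel $k_\lambda$ of $PW$ satisfies $k_\lambda(\lambda)=\|k_\lambda\|_2^2=|\Omega|$. Taking $f=k_\lambda$ in \eqref{parseval} shows that $k_\lambda$ vanishes at the other points of $\Lambda$. Thus the kernels are orthogonal, and they are complete by \eqref{parseval}.

For $d=2$ we use the coordinates
\begin{equation}\label{s}
  s=\Big(\frac{z_1+z_2}2,\ \frac{z_1-z_2}2\Big),
\end{equation}
in which $\Omega$ becomes $Q=[-1/2,1/2]^2$ and $k_\lambda$ is a multiple of $\sinc(s-\lambda)$. Any two points of a spectrum therefore differ by a nonzero integer in one coordinate. Suppose two of them have first coordinates that are incongruent modulo $1$. Their second coordinates are then congruent. Any further point is incongruent to one of these two in the first coordinate, so all second coordinates are congruent.

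Thus, after possibly interchanging $s_1$ and $s_2$, the spectrum lies on the lines $s_2\in\beta+\Z$ for some $\beta$. Points on the same line differ by integers, so the spectrum is contained in a sheared checkerboard. The exponentials of the latter are orthogonal, and completeness forces equality.
\end{proof}

Arguing by contradiction, we obtain the following consequence for $d=2$. Given $\rho$ and $\e$, there are $i_0$ and $\eta>0$ such that every node $x$ of a separated set $X$ that is not $(\rho,\e)$-regular satisfies
\begin{equation}\label{irregular}
  \sum_{i\le i_0}\int_{|t-x|\le1}\Delta_{g_i}(t;X)^2\,dt\ge\eta.
\end{equation}

The last lemma is the low rank approximation of the Cauchy kernel that is familiar from the fast multipole method \cite{GR}.

\begin{lem}\label{lem-Cauchy}
For an interval $I$ of length $R\ge2$ there is a space $\mathcal P$ of functions on $I$, with $\dim\mathcal P\le C\log^2R$, that has the following property. If $\tau\in\R$ and $\dist(\tau,I)\ge1$, then $t\mapsto1/(\tau-t)$ differs from an element of $\mathcal P$ by at most $R^{-20}\dist(\tau,I)^{-2}$ on $I$.
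\end{lem}
\begin{proof}
Divide $I$ into $O(\log R)$ subintervals, each of length at most $1$ plus its distance from the endpoints of $I$. Let $\mathcal P$ consist of the functions that are polynomials of degree less than $q$ on each subinterval. If a subinterval has center $t_0$ and length $2h$, then $|\tau-t_0|\ge3h$. On this subinterval the Taylor remainder of $1/(\tau-t)$ at $t_0$ is at most
$$\Big(\frac h{|\tau-t_0|}\Big)^q\frac1{|\tau-t|}\le3^{1-q}R\,\dist(\tau,I)^{-2}.$$
A suitable $q=O(\log R)$ gives the claim.
\end{proof}

\section{Asymptotics of the maximal Vandermonde determinant}

Let $X$ be a Fekete set, and let $G$ be the operator on $\P_n$ defined by
$$\langle Gp,q\rangle=\frac1N\sum_{x\in X}p(x)q(x).$$
Its norm is bounded by Lemma \ref{lem-basic}(iii). Moreover,
\begin{equation}\label{G}
  \det G=\frac{V_n^2}{N^N},\qquad \tr G=\frac1N\sum_{x\in X}K(x),\qquad K=\sum_{|k|\le n}\varphi_k^2.
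\end{equation}

We begin with $d=2$ and a lower bound for $V_n$. The Padua points are
$$X_P=\Big\{\Big(\cos\frac{r\pi}n,\ \cos\frac{u\pi}{n+1}\Big):~0\le r\le n,\ 0\le u\le n+1,\ r+u\text{ even}\Big\}.$$
Their cubature formula \cite{Bos06} is the sum
$$\frac1{n(n+1)}{\sum_r}''{\sum_u}''\big(1+(-1)^{r+u}\big)f\Big(\cos\frac{r\pi}n,\ \cos\frac{u\pi}{n+1}\Big),$$
where the double primes halve the two end terms. Consider $f=T_a(x_1)T_b(x_2)$ with $a+b\le2n$. The alternating part vanishes, since it could only be nonzero for $a=n$ and $b=n+1$. The remaining part equals the Chebyshev integral of $f$, except when $(a,b)=(2n,0)$.

Hence the Gram matrix of the $\varphi_k$ for this formula is diagonal, with one entry $2$ and all others $1$. Every weight is at most $2/(n(n+1))$, so
\begin{equation}\label{lower}
  V_n^2\ge V(X_P)^2\ge\Big(\frac{n(n+1)}2\Big)^N\ge N^Ne^{-Cn}.
\end{equation}

Next we bound the trace. Write $\theta=\pi z_1/n$ and $\phi=\pi z_2/n$. Since $\varphi_k(\cos\theta)^2=1+\cos2k\theta$ for $k\ge1$, we have $K=N+A(\theta)+A(\phi)+E(\theta,\phi)$, where
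\begin{align*}
  A(\theta)&=\sum_{k=1}^n(n+1-k)\cos2k\theta=\frac12\Big[\frac{\sin^2(n+1)\theta}{\sin^2\theta}-(n+1)\Big],\\
  E(\theta,\phi)&=\sum_{\substack{k,l\ge1\\k+l\le n}}\cos2k\theta\cos2l\phi
  =\sum_{k=1}^n\cos2k\theta\Big[\frac{\sin(2n-2k+1)\phi}{2\sin\phi}-\frac12\Big].
\end{align*}
Put $M(\alpha)=\min(n,1/|\sin\alpha|)$. Then $A(\theta)\le CM(\theta)^2$. By separation, the sum of $M(\theta)^2+M(\phi)^2$ over the nodes is $O(n^3)$.

At the $O(n)$ nodes with $\sin\phi<1/n$ we use $|E|\le N$. At the other nodes, summing geometric series gives
$$|E|\le n+M(\phi)\big[M(\theta+\phi)+M(\theta-\phi)\big].$$
The sum of the last term over the nodes is $O(n^2\log^2n)$. Altogether,
\begin{equation}\label{trace}
  \tr G\le N+Cn.
\end{equation}
Since $\log\det G\le\tr G-N$, we obtain $V_n^2\le N^Ne^{Cn}$. Combining \eqref{HS}, \eqref{lower} and \eqref{trace} also gives $\|G-I\|_\HS^2\le Cn$. Finally, $\varphi_k$ has leading coefficient $2^{k-1/2}$ for $k\ge1$, and $\sum_{|k|\le n}|k|=2nN/3$, which allows us to pass to the monomial basis. This proves our first theorem.

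\begin{thm}\label{thm-det}
Let $d=2$. Both $V_n^2$ and $V(X_P)^2$ equal $N^Ne^{O(n)}$. Equivalently,
\begin{equation}
  \log\max_X\big|\det(x_1^kx_2^l)_{k+l\le n,\ x\in X}\big|=-\frac{2nN}3\log2+\frac N2\log(4N)+O(n),
\end{equation}
and the Padua points attain this value. Every Fekete set satisfies $\|G-I\|_\HS^2\le Cn$.
\end{thm}

We now return to an arbitrary $d$ and relate $G-I$ to the position of the nodes. Let $g\in PW$ be a Schwartz function. For $t\in D$, put $p_t(z)=\sum_{w\in W}g(wz-t)$, which belongs to $\P_n$ by \eqref{periodize}, and let $\tau(t)=\dist(t,\partial D)$. The terms with $w\ne\mathrm{id}$ involve only arguments of length at least $\tau(t)$. The decay of $g$ and Lemma \ref{lem-basic}(ii) therefore give
$$\sum_{x\in X}p_t(x)^2=\sum_{x\in X}g(x-t)^2+O\Big(\frac1{1+\tau}\Big),\qquad
  \int_Dp_t^2=\|g\|_2^2+O\Big(\frac1{1+\tau}\Big).$$
Since $N/n^d=|\Omega|+O(1/n)$, it follows that
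\begin{equation}\label{Delta}
  \Delta_g(t;X)=N\langle(G-I)p_t,p_t\rangle+O\Big(\frac1{1+\tau}\Big).
\end{equation}

For $q\in\P_n$ we have $\langle p_t,q\rangle=n^{-d}\int_{\R^d}g(z-t)q(z)\,dz$. By the Cauchy--Schwarz inequality,
$$\int_D\langle p_t,q\rangle^2\,dt\le Cn^{-d}\|q\|^2.$$
Letting $q$ run through the images under $G-I$ of an orthonormal basis, we find
$$\int_D\|(G-I)p_t\|^2\,dt\le Cn^{-d}\|G-I\|_\HS^2.$$
As $\|p_t\|^2\le Cn^{-d}$, formula \eqref{Delta} yields
\begin{equation}\label{global}
  \int_D\Delta_g(t;X)^2\,dt\le C\big(\|G-I\|_\HS^2+n^{d-1}\big).
\end{equation}

This estimate shows that Theorem \ref{thm-det} has no analogue in higher dimensions. Let $d\ge3$ and $\theta_i=\pi z_i/n$. Each term in the expansion of $K-N$ contains a factor $\cos2k_i\theta_i$ that is summed over an interval of values of $k_i$. Hence $|K-N|\le Cn^{d-1}\sum_iM(\theta_i)$, and separation gives $\tr G=N+o(N)$.

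Suppose that $\log\det G\ge-o(N)$ along a sequence of degrees. By \eqref{HS} and \eqref{global}, the mean of $\Delta_{g_i}(t;X)^2$ over $D$ tends to zero for every $i$. Averaging and a diagonal argument give points $y_n\in D$ such that the sets $X-y_n$ satisfy the hypothesis of Lemma \ref{lem-limit}. Thus $\Omega$ has a spectrum.

However, Greenfeld and Lev \cite{GL} proved that all facets of a convex polytope with a spectrum are centrally symmetric. The facets of $\Omega$ are simplices of dimension at least two, so we have a contradiction. In the other direction, the mean of $V(X)^2$ over independent nodes with the Chebyshev distribution is $N!$. We conclude as follows.

\begin{thm}
For every $d\ge3$ there is $c_d>0$ such that, for all large $n$,
$$e^{-N}N^N\le V_n^2\le e^{-c_dN}N^N.$$
\end{thm}

\section{Crystallization of Fekete points}

Let $d=2$. Theorem \ref{thm-det} and \eqref{global} control the nodes on average. To control them in every region, we compare them locally with a piece of the checkerboard lattice.

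We work in the coordinates \eqref{s}. There the checkerboard lattice is $\Z^2$, the functions of $PW$ have Fourier transforms supported in $Q$, and
$$\Delta_g(t;X)=\sum_{x\in X}g(x-t)^2-\|g\|_2^2.$$
Let $R$ be a large integer, and consider a square $B$ of side $R$, which after a translation of the coordinates is $[0,R]^2$. Assume that $B^+=[-1,R+1]^2$ lies in the interior of $D$. Put
$$J=\{0,1,\ldots,R\},\qquad X^+=X\cap B^+,\qquad m=|X^+|.$$
By separation, $m\le CR^2$.

We first sharpen this bound on $m$. For $x\in X^+$, let
$$f_x(s)=\ell_x(s)\sinc\big((s-x)/R\big).$$
Then $f_x(x')=\delta_{xx'}$ on $X^+$ and $\|f_x\|_2\le R$, and the Fourier transform of $f_x$ is supported in $(1+1/R)Q$. In the variable $\sigma=(1+1/R)s$, the sampling theorem gives
$$f_x=\sum_{j\in\Z^2}c_{x,j}\sinc(\sigma_1-j_1)\sinc(\sigma_2-j_2),\qquad \sum_jc_{x,j}^2\le CR^2,$$
and $B^+$ becomes $I'\times I'$ for an interval $I'$ of length at most $R+4$.

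Whenever $\dist(j_i,I')\ge1$, we use Lemma \ref{lem-Cauchy} to replace
$$\sinc(\sigma_i-j_i)=\frac{(-1)^{j_i}\sin\pi\sigma_i}{\pi(\sigma_i-j_i)}$$
by an element of $\sin(\pi\sigma_i)\,\mathcal P$. By the Cauchy--Schwarz inequality, this changes $f_x$ on $B^+$ by $O(R^{-19})$. The modified functions all lie in one space of dimension at most $(R+C\log^2R)^2$. Their matrix of values on $X^+$ differs from the identity by $O(R^{-17})$ in norm, so it is invertible. Consequently,
\begin{equation}\label{m-upper}
  m\le R^2+CR\log^2R.
\end{equation}

Next we construct many polynomials that are concentrated on $B^+$. Take $\mathcal P$ from Lemma \ref{lem-Cauchy} for $I=[0,R]$, and define
$$\mathcal E=\Big\{c\in\R^J:~\sum_{j\in J}(-1)^jc_jP(j)=0\text{ for all }P\in\mathcal P\Big\}.$$
This space has codimension $O(\log^2R)$. For a unit vector $c\in\mathcal E$, the function
$$f_c(\tau)=\sum_{j\in J}c_j\sinc(\tau-j)=\frac{\sin\pi\tau}\pi\sum_{j\in J}\frac{(-1)^jc_j}{\tau-j}$$
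satisfies $|f_c|\le1$ everywhere, and $|f_c(\tau)|\le R^{-19}\dist(\tau,I)^{-2}$ when $\dist(\tau,I)\ge1$.

Choose an orthonormal basis of $\mathcal E$. The tensor products $e_\alpha=c\otimes c'$ of its elements form an orthonormal system in $\R^{J\times J}$, of size
\begin{equation}\label{m'}
  m'=(\dim\mathcal E)^2\ge R^2-CR\log^2R.
\end{equation}
Put $f_\alpha(s)=f_c(s_1)f_{c'}(s_2)$ and $p_\alpha=\sum_{w\in W}f_\alpha\circ w\in\P_n$. The sum of $|f_\alpha|$ over any family of points outside $B^+$, with a bounded number in each unit square, is $O(R^{-18})$. Since $wD$ does not meet $B^+$ for $w\ne\mathrm{id}$, we have
$$p_\alpha(y)=e_\alpha(y)+O(R^{-18}),\qquad y\in J^2.$$
On the other hand, the Lagrange formula and the bound $|\ell_x|\le1$ give
$$p_\alpha(y)=\sum_{x\in X}p_\alpha(x)\ell_x(y)=\sum_{x\in X^+}f_\alpha(x)\ell_x(y)+O(R^{-18}).$$

Let $H$ be the matrix with columns $e_\alpha$, and define
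$$F_0=\big(\sinc(x-y)\big)_{y\in J^2,\ x\in X^+},\qquad F=H^TF_0,\qquad L=\big(\ell_x(y)\big)_{x\in X^+,\ y\in J^2}.$$
The two expressions for $p_\alpha(y)$ show that $FLH=I+O(R^{-16})$ in norm. In particular,
\begin{equation}\label{FLH}
  m\ge m',\qquad \det(FLH)\ge1/2.
\end{equation}

We now use Lemma \ref{lem-basic}(i) for minors of size $m'$. The squares of the maximal minors of $H$ add up to $1$, and each minor of $L$ is at most $1$ in absolute value. The Cauchy--Binet formula and the Cauchy--Schwarz inequality therefore give
$$\frac14\le\det(FF^T)\det\big((LH)^TLH\big)\le\det(FF^T)\binom m{m'}\binom{(R+1)^2}{m'}.$$
By \eqref{m-upper} and \eqref{m'}, both $m-m'$ and $(R+1)^2-m'$ are $O(R\log^2R)$. Hence
$$\log\det(FF^T)\ge-CR\log^3R.$$
Since $\sum_{y\in\Z^2}\sinc^2(x-y)=1$, we also have $\tr(FF^T)\le m$. The norm of $F_0$ is bounded by Lemma \ref{lem-basic}(iii). Thus \eqref{HS} gives $\|FF^T-I\|_\HS^2\le CR\log^3R$.

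The matrix $FF^T-I$ is the compression of the bounded matrix $F_0F_0^T-I$ to a subspace of codimension $O(R\log^2R)$. It follows that
\begin{equation}\label{F0}
  \|F_0F_0^T-I\|_\HS^2\le CR\log^3R.
\end{equation}

It remains to translate \eqref{F0} into a bound for $\Delta_g$. Let $g\in PW$ be a Schwartz function. For $t\in B$, put $c_t=(g(y-t))_{y\in J^2}$ and $\tau=\dist(t,\partial B)$. The sampling theorem gives
$$g(s-t)=\sum_{y\in\Z^2}g(y-t)\sinc(s-y),\qquad \sum_{y\in\Z^2}g(y-t)^2=\|g\|_2^2.$$
The coefficients with $y\notin J^2$ have $\ell^2$ norm $O(1/(1+\tau))$, and so do the values $g(x-t)$ at the nodes outside $B^+$. By Lemma \ref{lem-basic}(iii),
$$\Delta_g(t;X)=\big\langle(F_0F_0^T-I)c_t,c_t\big\rangle+O\Big(\frac1{1+\tau}\Big).$$
We have $|c_t|\le C$, and $\int_B\langle c_t,v\rangle^2\,dt\le C|v|^2$ for every vector $v$. Applying the latter to the rows of $F_0F_0^T-I$ and using \eqref{F0}, we obtain
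\begin{equation}\label{local}
  \int_B\Delta_g(t;X)^2\,dt\le CR\log^3R.
\end{equation}

We can now count the irregular nodes. By separation, the unit discs centered at the nodes have bounded overlap. Summing \eqref{irregular} and applying \eqref{local} to $g_1,\ldots,g_{i_0}$ shows that $B$ contains $O(R\log^3R)$ irregular nodes; the nodes near $\partial B$ contribute only $O(R)$. In the same way, \eqref{global} and Theorem \ref{thm-det} show that $D$ contains $O(n)$ irregular nodes. Furthermore, $m=R^2+O(R\log^2R)$ by \eqref{m-upper}, \eqref{m'} and \eqref{FLH}.

A diamond of radius $R$ in the coordinates $z$ is a square of side $R$ in the coordinates $s$. If it lies in $D$, it contains a square $B^+$ as above that misses only $O(R)$ of its nodes. Bounded values of $R$ are covered by separation. We have thus proved our main theorem.

\begin{thm}\label{thm-main}
Given $\rho,\e>0$, there is a constant $C$ such that every set $X$ of Fekete points of any degree $n$ on the square has the following properties in the coordinates \eqref{z}.
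\begin{enumerate}[(i)]
\item All but at most $Cn$ nodes of $X$ are $(\rho,\e)$-regular.
\item If $R\ge2$ and the diamond $\{z:|z_1-a|+|z_2-b|\le R\}$ lies in $D$, then all but at most $CR\log^3R$ of its nodes are $(\rho,\e)$-regular.
\item Each such diamond contains $R^2+O(R\log^2R)$ nodes, with an absolute implied constant.
\end{enumerate}
\end{thm}

\end{document}
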